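# Lower bounds for the number of supersingular primes of an elliptic curve

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E$ be a non-CM elliptic curve over $\mathbb Q$, or over a number field with a real place. We prove unconditionally that, for all large $x$, the curve $E$ has at least $\exp\big(c\log\log x/(\log\log\log x)^2\big)$ supersingular primes up to $x$. For arbitrarily large $x$ it has $\gg(\log x)^2/(\log\log x)^5$ of them. The best previous bound was $\log\log x$, even under GRH. Over an arbitrary number field, we prove that one supersingular prime of degree one, outside an explicit finite set, forces infinitely many.

## 1. Introduction

Let $E$ be an elliptic curve without complex multiplication over a number field $K$. Let $\pi_E^{r,f}(x)$ count the primes of $K$ of degree $f$ and norm at most $x$ at which the trace of Frobenius is $r$. The Lang–Trotter conjecture [LT], in the number field form stated by James and Smith [JS, Conjecture 1], predicts the growth of this function. In particular, it predicts
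$$\pi_E^{0,1}(x)\sim C_E\,\frac{\sqrt x}{\log x},\qquad C_E\ge0,$$
for supersingular primes of degree one. James and Smith, like most authors on the subject, prove cases of the conjecture on average over $E$. This paper concerns lower bounds for an individual curve.

### Previous results

Write $\log_k$ for the $k$-fold iterated logarithm. Elkies proved that there are infinitely many supersingular primes when $K=\mathbb Q$ [E1], and when $K$ has a real place [E2]. Over totally imaginary fields this is known only in special cases. For $K=\mathbb Q$ the best bounds are:

* $\pi_E^{0,1}(x)\gg\log_2x$ under GRH (Elkies and Murty; see [E3], [FM]);
* $\pi_E^{0,1}(x)\gg\log_3x/(\log_4x)^{1+\varepsilon}$, and $\pi_E^{0,1}(x)=\Omega(\log_2x)$, unconditionally (Fouvry and Murty [FM]);
* $\pi_E^{0,1}(x)\ll x^{3/4}$ (Elkies and Murty [E3], using Kaneko [K]).

See [W] and [DFW] for accounts written in 2026.

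### New results

Let $\varphi\in\mathbb Z[X]$ be the primitive minimal polynomial of the $j$-invariant $j_E$. Let $d$ be its degree and $a_d$ its leading coefficient. Put
$$\mathcal S=\{p:\ \varphi\text{ has a root in }\mathbb F_p\text{ that is a supersingular }j\text{-invariant}\},\qquad S(x)=\#\{p\in\mathcal S:p\le x\}.$$
Call a prime *regular* if it does not divide $6\,a_d\operatorname{disc}(\varphi)\,\varphi(0)\,\varphi(1728)$. This integer is nonzero because $E$ has no CM.

If $K=\mathbb Q(j_E)$, and in particular if $K=\mathbb Q$, then $\pi_E^{0,1}(x)\ge S(x)-O(1)$. For any $K$, the number of supersingular primes of norm at most $x$ is at least $S(x^{1/[K:\mathbb Q]})-O(1)$. So the lower bounds below also hold for these counting functions.

**Theorem A.** *There is an absolute constant $c>0$ such that, if $\mathbb Q(j_E)$ has a real place, then*
$$S(x)\ \ge\ \exp\Big(c\,\frac{\log_2x}{(\log_3x)^2}\Big)\qquad\text{for all }x\ge x_0(E).$$
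*If no quadratic Dirichlet $L$-function vanishes in some fixed half-plane $\operatorname{Re}s>\theta$ with $\theta<1$, then $(\log_3x)^2$ may be replaced by $\log_3x$, with $c$ depending on $\theta$.*

The unconditional bound exceeds every power of $\log_2x$. The zero-free half-plane is the main theorem of the recent preprint [O], with $\theta=7/8$. Nothing else in this paper uses it.

**Theorem B.** *Let $K$ be any number field, and suppose that $\mathcal S$ contains a regular prime. Then $\mathcal S$ is infinite, and*
$$\limsup_{x\to\infty}\ S(x)\,\frac{(\log_2x)^5}{(\log x)^2}>0 .$$
*More precisely, if $S(x)\ll x^\theta$ for some $\theta<1/2$, then $S(x)\gg(\log x)^2/(\log_2x)^5$ for all large $x$.*

By Theorem A, the hypothesis of Theorem B holds whenever $\mathbb Q(j_E)$ has a real place. Thus, for every elliptic curve over $\mathbb Q$, the sum $\sum(\log p)^{-s}$ over supersingular primes diverges for every $s<2$.

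Over a totally imaginary field, one prime certifies the hypothesis. For example, let $j_E=1732+3i$, so that $\varphi=(X-1732)^2+9$. The prime $13$ is regular, and the supersingular invariant $5\in\mathbb F_{13}$ is a root of $\varphi$. Hence $E$ has infinitely many supersingular primes.

These bounds remain far below the conjectured $\sqrt x/\log x$. They say nothing about curves whose supersingular primes all have degree greater than one.

### The method

As in [E1, E2], quadratic reciprocity forces a supersingular prime to divide a certain value of a class polynomial of discriminant $D$. Elkies avoids $n$ known primes by making all of them split in $\mathbb Q(\sqrt D)$. This requires $|D|$ exponential in $n$, which is the source of the $\log_2x$ barrier. We make two changes.

1. We take $D$ with many prime factors. The forced prime $p$ then satisfies a quadratic condition at *each* factor. So $O(\log n)$ well-chosen factors exclude $n$ small primes.
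2. We count large primes instead of excluding them. A prime $p$ can be the forced prime only if $D$ is essentially a value of a binary quadratic form of discriminant $-p$ or $-4p$. Such values are sparse.

For Theorem B we also replace the real place by the given supersingular prime.

The link between supersingular invariants in $\mathbb F_p$ and binary forms goes back to Ibukiyama [I] and Kaneko [K]; see also [XZDQ]. Positioning a real singular modulus by a ratio of auxiliary primes is an idea from [E2].

Implied constants may depend on $\varphi$, except in Section 4, where they are absolute. The letters $p,q,r,\ell$ denote primes from now on, and $\omega(n)$ is the number of distinct prime factors of $n$.

## 2. Class polynomials and binary forms

Let $N>1$ be squarefree, let $D\in\{-N,-4N\}$ be a discriminant, and put $k=\mathbb Q(\sqrt{-N})$. We use the following standard facts [C, L].

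* The class polynomial $H_D\in\mathbb Z[X]$ is monic and irreducible. Its roots are the values $j\big((-b+\sqrt D)/2a\big)$, where $(a,b,c)$ runs over the classes of primitive positive forms of discriminant $D$.
* Each root generates the ring class field $H$ over $k$. We have $\operatorname{Gal}(H/\mathbb Q)=\operatorname{Cl}(D)\rtimes\mathbb Z/2$, with $\mathbb Z/2$ acting by inversion. We call the elements outside $\operatorname{Cl}(D)$ *reflections*.
* $H_D$ has exactly $\#\operatorname{Cl}(D)[2]$ real roots.
* (Deuring) If $p$ does not split in $k$, the roots of $H_D$ are supersingular modulo every prime above $p$.

Define
$$T_D=\prod_{H_D(z)=0}\varphi(z).$$
This is a nonzero integer, since $E$ has no CM. A reduced form $(a,b,c)$ has $a\le\sqrt{|D|}$ and contributes at most $O(\sqrt{|D|}/a)$ to $\log|T_D|$. There are $O(2^{\omega(a)})$ reduced forms with a given $a$. Summing over $a$ gives the well-known bound
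$$\log|T_D|\ll\sqrt N(\log N)^2.\tag{1}$$

Let $E_t$ be the curve $y^2=x^3+3\kappa x+2\kappa$, where $\kappa=t/(1728-t)$. It has $j$-invariant $t$, and it is an elliptic curve over any ring in which $6t(1728-t)$ is a unit.

Let $p\ge5$, and let $j_0\in\mathbb F_p\setminus\{0,1728\}$ be supersingular. The geometric endomorphism ring $R$ of $E_{j_0}$ is a maximal order in the quaternion algebra ramified at $p$ and $\infty$. It contains the Frobenius endomorphism $\varpi$, and $\varpi^2=-p$. Put
$$\Lambda=\{\alpha\in R:\ \alpha\varpi=-\varpi\alpha\},\qquad Q_{j_0}=\deg|_\Lambda .$$
Equivalently, $\Lambda$ consists of the endomorphisms negated by the $p$-power automorphism of $\overline{\mathbb F}_p$. It is a lattice of rank two, and $\alpha^2=-Q_{j_0}(\alpha)$ for $\alpha\in\Lambda$.

**Lemma 1.**

(a) *$Q_{j_0}$ is a primitive positive definite form of discriminant $-p$ or $-4p$. It represents $-1$ over $\mathbb Z_r$ for every $r\ne p$.*

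(b) *Let $L/\mathbb Q_p$ be a finite extension with residue field $\mathbb F_p$, such that $L(\sqrt{-N})/L$ is unramified of degree two. If $H_D$ has a root $z\in L$ reducing to $j_0$, then $Q_{j_0}$ represents $N$.*

*Proof.* (a) The order $\mathcal O=R\cap\mathbb Q(\varpi)$ has discriminant $-p$ or $-4p$.

Let $r\neq p$. Then $R_r$ is the full endomorphism ring of the $r$-adic Tate module. So the Tate module is a proper fractional ideal of the quadratic order $\mathcal O_r$, and is therefore isomorphic to $\mathcal O_r$. Under this isomorphism, $\Lambda_r$ consists of the maps $y\mapsto\gamma\bar y$ with $\gamma\in\mathcal O_r$. Such a map has determinant $-\gamma\bar\gamma$. Thus $Q_{j_0}$ is equivalent over $\mathbb Z_r$ to the negative of the norm form of $\mathcal O_r$.

At $p$, conjugation by $\varpi$ gives an orthogonal decomposition $R_p=\mathbb Z_p[\varpi]\oplus\Lambda_p$. The Gram determinants of $R_p$ and $\mathbb Z_p[\varpi]$ have valuations $2$ and $1$. So that of $\Lambda_p$ has valuation $1$.

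Hence $Q_{j_0}$ is primitive at every prime and has the same discriminant as $\mathcal O$.

(b) The curve $E_z/L$ has good reduction $E_{j_0}$. Its endomorphism $\sqrt{-N}$ is defined over $L(\sqrt{-N})$ and is negated by the nontrivial automorphism of that field over $L$. This automorphism induces the $p$-power map on the residue field. So the reduction of $\sqrt{-N}$ lies in $\Lambda$, and it has degree $N$. ∎

For a regular $p\in\mathcal S$, let $\mathcal R_p$ be the set of integers represented by at least one of the forms $Q_{j_0}$, where $j_0$ runs over the supersingular roots of $\varphi$ in $\mathbb F_p$. There are at most $d$ such forms.

**Lemma 2.** *Let $m$ be squarefree and $W\ge1$. The number of squarefree $N\in\mathcal R_p$ with $m\mid N$ and $N\le mW$ is at most*
$$d\,2^{\omega(m)}\big(1+7W/\sqrt p\big).$$

*Proof.* Fix one form $Q$. It is primitive, so its zeros modulo any prime lie on at most two lines. The vectors $\alpha$ with $m\mid Q(\alpha)$ therefore lie in at most $2^{\omega(m)}$ sublattices of index $m$. In the Euclidean metric given by $Q$, each sublattice has covolume $\Delta\ge m\sqrt p/2$.

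Distinct squarefree values come from non-proportional vectors. Suppose one sublattice contains $t\ge2$ pairwise non-proportional vectors in the disc $Q\le mW$. Order these vectors and their negatives by angle. Consecutive vectors span $2t$ triangles in the disc, with disjoint interiors and each of area at least $\Delta/2$. Hence $t\le\pi mW/\Delta\le7W/\sqrt p$. ∎

## 3. Composite discriminants

In this section $N\equiv2$ or $3\pmod4$ is squarefree, and $D$ is the discriminant of $k=\mathbb Q(\sqrt{-N})$. Thus $H$ is the Hilbert class field.

**Lemma 3.** *Suppose that $21\mid N$ and $T_D<0$. Then there is a prime $p\in\mathcal S$ dividing $T_D$ such that*
$$\Big(\frac{-p}{\ell}\Big)=1\qquad\text{for every odd prime }\ell\mid N,\ \ell\neq p.\tag{2}$$
*If this $p$ is regular, then $N\in\mathcal R_p$.*

*Proof.* Let $z$ be a real root of $H_D$ and let $F=\mathbb Q(z)$. Then $\operatorname{Gal}(H/F)$ is generated by complex conjugation $\tau$. By genus theory, $H$ contains $\sqrt{\ell^*}$ for each odd $\ell\mid N$, where $\ell^*=\big(\frac{-1}\ell\big)\ell$. In particular
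$$H=F(\sqrt{-3})=F(\sqrt{-7}),$$
so $H/F$ is unramified at all finite places.

The algebraic integer $\beta=\varphi(z)$ has norm $T_D<0$, so it is negative at an odd number of real places of $F$. By the product formula for the Hilbert symbol $(\beta,-3)$, there is a prime $\mathfrak p$ of $F$, inert in $H$, with $v_{\mathfrak p}(\beta)$ odd. Let $\mathfrak P$ be the prime of $H$ above $\mathfrak p$, and let $p$ be the rational prime below it. Then $p\mid T_D$.

The decomposition group of $\mathfrak P$ contains $\tau$, so $p$ does not split in $k$. If $p$ is inert in $k$, the prime of $k$ above it is principal. If $p$ is ramified, that prime has degree one and its square is principal. In both cases $f(\mathfrak P/p)\le2$. Since $f(\mathfrak P/\mathfrak p)=2$, the residue field of $\mathfrak p$ is $\mathbb F_p$. So $z\bmod\mathfrak p$ is a supersingular root of $\varphi$ in $\mathbb F_p$, and $p\in\mathcal S$.

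It also follows that $\tau(y)\equiv y^p\pmod{\mathfrak P}$ for all integers $y$ of $H$. For an odd $\ell\mid N$ with $\ell\ne p$, the Frobenius of $p$ in $\mathbb Q(\sqrt{\ell^*})$ is therefore complex conjugation. So $p$ splits there exactly when $\ell^*>0$. By quadratic reciprocity this says $\big(\frac p\ell\big)=\big(\frac{-1}\ell\big)$, which is (2).

The last assertion is Lemma 1(b) with $L=F_{\mathfrak p}$. ∎

We can arrange $T_D<0$ by a condition on the size of one prime factor of $N$.

**Lemma 4.** *Suppose that $\varphi$ has a real root. There are $\delta\in\{1,2\}$ and real numbers $1<t_1<t_0$, depending only on $\varphi$, with the following property. Let $N=u\ell$ be squarefree, where*
$$u>1,\qquad \ell\text{ is prime},\qquad t_1<\ell/u<t_0.$$
*Suppose that $N\equiv3\pmod 4$ if $\delta=1$, and that $N\equiv2\pmod4$ if $\delta=2$. Then $T_D<0$.*

*Proof.* The functions
$$J_1(t)=j\Big(\frac{1+i\sqrt t}2\Big),\qquad J_2(t)=j(i\sqrt t)$$
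are homeomorphisms from $(1,\infty)$ onto $(-\infty,1728)$ and $(1728,\infty)$ respectively. Since $\varphi(1728)\ne0$, we can choose $\delta$ so that $\psi=\varphi\circ J_\delta$ has a zero. Let $t_0$ be its largest zero. Choose $t_1\in(\max(1,t_0/4),t_0)$ so that $\psi$ has no zero in $[t_1,t_0)$. The roots of $\varphi$ are simple, so $\psi$ has a constant sign $s$ on $(t_0,\infty)$ and the sign $-s$ on $(t_1,t_0)$.

Each factorization $N=ab$ with $0<a<b$ gives a real root $J_\delta(b/a)$ of $H_D$. It comes from the form $(a,-a,(a+b)/4)$ if $\delta=1$, and from $(a,0,b)$ if $\delta=2$. These roots are distinct, and their number is $2^{\omega(N)-1}=\#\operatorname{Cl}(D)[2]$. So they are all the real roots.

Since $\ell>u$, the ratios $b/a$ are the numbers $e^2\ell/u$ with $e\mid u$. The ratio with $e=1$ lies in $(t_1,t_0)$. The other ratios exceed $4t_1>t_0$, and their number $2^{\omega(u)}-1$ is odd. So the real roots contribute the sign $(-s)s=-1$ to $T_D$. The other roots come in conjugate pairs and contribute a positive factor. ∎

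## 4. Excluding small primes

Say that an odd prime $\ell$ *excludes* $p$ if $\big(\frac{-p}{\ell}\big)=-1$. The next lemma is a variant of Linnik's large sieve argument for least nonresidues.

**Lemma 5.** *Let $Y$ be large, and let $\mathcal P$ be a set of at most $Y^{1/20}$ primes, all at most $Y$. There is an odd squarefree multiple $m$ of $21$ such that every $p\in\mathcal P$ is excluded by a prime factor of $m$, and*
$$2^{\omega(m)}\le Y^{2/5},\qquad\log m\ll\log Y\,(\log_2Y)^2.$$
*Given a zero-free half-plane as in Theorem A, one can take $\log m\ll_\theta\log Y\log_2Y$.*

*Proof.* We choose prime factors greedily. At each step, let $n$ be the number of primes of $\mathcal P$ not yet excluded. Let $\chi_p$ be the primitive character of $\mathbb Q(\sqrt{-p})$. These characters are distinct and have conductors at most $4Y$.

*First stage: $n\ge2(\log Y)^2$.* Put
$$\nu=\Big\lfloor\frac{\log(n/2)}{2\log_2Y}\Big\rfloor\ge1,\qquad y=(4Y)^{2/\nu}\ge(\log Y)^4 .$$
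Let $P\ge y/(2\log y)$ be the number of odd primes up to $y$, and put $A_p=\sum_{2<\ell\le y}\chi_p(\ell)$. Expanding the power gives
$$A_p^\nu=\sum_{w\le y^\nu}b_w\chi_p(w),\qquad 0\le b_w\le\nu!,\qquad\sum_wb_w=P^\nu .$$
The large sieve [IK, Theorem 7.13] gives
$$\sum_\chi\Big|\sum_{w\le V}b_w\chi(w)\Big|^2\le(U^2+V)\sum_w|b_w|^2,$$
where $\chi$ runs over the primitive characters of conductor at most $U$. Taking $U=4Y$ and $V=y^\nu=U^2$, we get $\sum_p|A_p|^{2\nu}\le2y^\nu\nu!P^\nu$. So the number of $p$ with $|A_p|>P/2$ is at most
$$2\,\nu!\,(4y/P)^\nu\le2(8\nu\log y)^\nu=2(16\log4Y)^\nu\le(\log Y)^{2\nu}\le n/2 .$$

Every other $p$ is excluded by at least $(P/2-1)/2\ge P/5$ of the odd primes up to $y$. Hence some $\ell\le y$ excludes at least $n/10$ of the remaining primes. Choose this $\ell$. It satisfies
$$\log\ell\ll\frac{\log Y\log_2Y}{\log n}.$$

Each step decreases $\log n$ by at least $\log(10/9)>0.105$. So this stage has at most $\frac12\log Y$ steps, and the sum of $1/\log n$ over its steps is $O(\log_2Y)$. The logarithms of the chosen primes therefore sum to $O(\log Y(\log_2Y)^2)$.

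*Second stage: $1\le n<2(\log Y)^2$.* On odd positive integers $w$, the Jacobi symbol $\big(\frac{-p}w\big)$ is a nonprincipal character modulo $4p$. It equals $-1$ for a proportion at least $1/3-o(1)$ of the odd $w\le Y^2$, uniformly in $p\le Y$. By the Hardy–Ramanujan theorem, all but a proportion $o(1)$ of these $w$ have $\omega(w)\le2\log_2Y$.

So there is an odd $w\le Y^2$ with $\omega(w)\le2\log_2Y$ such that $\big(\frac{-p}w\big)=-1$ for at least $n/4$ of the remaining $p$. Each such $p$ is excluded by a prime factor of $w$. Choose all the prime factors of $w$.

This stage ends after $O(\log_2Y)$ steps. It uses $O((\log_2Y)^2)$ primes, whose logarithms sum to $O(\log Y\log_2Y)$.

Let $m$ be the least common multiple of $21$ and all the chosen primes. The bound for $\log m$ follows. Also $\omega(m)\le(\frac12+o(1))\log Y$, and $\frac12\log2<\frac25$.

Finally, given a zero-free half-plane with $\frac12\le\theta<1$, the explicit formula gives $A_p\ll y^\theta\log^2(Yy)$. Take $y=(\log Y)^B$ with $B$ large in terms of $\theta$. Then $|A_p|\le P/2$ for every $p\le Y$. We can therefore run the first stage with this $y$ until no primes remain, and each step has $\log\ell\ll_\theta\log_2Y$. ∎

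## 5. Proof of Theorem A

Let $x$ be large, and put
$$X=(\log x)^{1/5},\qquad Y=\exp\Big(c_1\frac{\log_2x}{(\log_3x)^2}\Big).$$
Choose the absolute constant $c_1>0$ so small that Lemma 5 gives $m\le X$. For large $x$ we have $Y\le X$, and every prime greater than $Y$ is regular.

Suppose, for a contradiction, that $S(x)\le Y^{1/20}$. Apply Lemma 5 to $\mathcal P=\mathcal S\cap[1,Y]$ to obtain $m$. With $\delta,t_0,t_1$ as in Lemma 4, consider the integers
$$N=\delta m\ell_1\ell_2,$$
where $\ell_1$ and $\ell_2$ are primes satisfying
$$X<\ell_1\le2X,\qquad m\ell_1\equiv3\pmod 4,$$
$$t_1<\frac{\ell_2}{\delta m\ell_1}<t_0,\qquad \ell_2\equiv1\pmod4 .$$
Since $\ell_2>\ell_1>m$, these integers are squarefree and distinct. They satisfy $N\le mW$ with $W=16t_0mX^2$. By the prime number theorem modulo $4$, their number is
$$\gg\frac X{\log X}\cdot\frac{mX}{\log X}\gg\frac W{(\log_2x)^2}.$$

Take any such $N$. Lemma 4 gives $T_D<0$, so Lemma 3 supplies a prime $p\in\mathcal S$ dividing $T_D$. Since $N\ll(\log x)^{4/5}$, the bound (1) shows that $p\le x$. By (2), no prime factor of $m$ excludes $p$, so $p>Y$. In particular $p$ is regular, and $N\in\mathcal R_p$.

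Thus the sets $\mathcal R_p$ with $p\in\mathcal S\cap(Y,x]$ cover all our integers $N$. By Lemma 2, and since $W\ge Y$,
$$\frac W{(\log_2x)^2}\ \ll\ S(x)\,2^{\omega(m)}\Big(1+\frac W{\sqrt Y}\Big)\ \ll\ W\,Y^{\frac1{20}+\frac25-\frac12}=W\,Y^{-1/20}.$$
This is false for large $x$, because $Y$ grows faster than any power of $\log_2x$. Hence $S(x)>Y^{1/20}$.

Given a zero-free half-plane, the same proof works with $Y=\exp(c_1\log_2x/\log_3x)$. ∎

## 6. Proof of Theorem B

Fix a regular prime $q\in\mathcal S$ and a supersingular root $j_0\in\mathbb F_q$ of $\varphi$. Let $R$, $\Lambda$ and $Q=Q_{j_0}$ be as in Section 2. We now use prime values of $N$.

### 6.1 The product formula

**Lemma 6.** *Let $\ell\equiv7\pmod8$, let $k=\mathbb Q(\sqrt{-\ell})$, and let $D\in\{-\ell,-4\ell\}$. For each place $v$ of $\mathbb Q$ that does not split in $k$, the polynomial $H_D$ has exactly one root $z_v\in\mathbb Q_v$. If every prime factor of $\varphi(1728)$ splits in $k$, then*
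$$\prod_{p\text{ inert in }k}(-1)^{v_p(\varphi(z_p))}=\varepsilon_D,\qquad\text{where }\ \varepsilon_D=\operatorname{sign}\big(\varphi(z_\infty)\varphi(1728)\big).\tag{3}$$

*Proof.* For both values of $D$, the class number is the odd number $h(-\ell)$, and $H$ is the Hilbert class field. All reflections are conjugate to complex conjugation, so each fixes exactly one root of $H_D$.

The inert primes of $k$ and the prime $(\sqrt{-\ell})$ are principal. So for every nonsplit $v$, a decomposition group at $v$ is generated by one reflection. This gives the unique root $z_v$. It also shows that $F=\mathbb Q[X]/(H_D)$ has exactly one place above $v$ with completion $\mathbb Q_v$, and that its other completions above $v$ contain $\sqrt{-\ell}$. The completions above a split $v$ contain $\sqrt{-\ell}$ as well. The product formula over $F$ therefore reads
$$\prod_{v\text{ nonsplit}}(\varphi(z_v),-\ell)_v=1 .$$

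The factor at an inert $p$ is $(-1)^{v_p(\varphi(z_p))}$. The factor at $\infty$ is the sign of $\varphi(z_\infty)$.

It remains to compute the factor at $\ell$. Inertia pairs off the roots other than $z_\ell$, so modulo $\ell$ the polynomial $H_D$ is $X-z_\ell$ times a square. By the Proposition in [E1], both $H_{-\ell}$ and $H_{-4\ell}$ are $X-1728$ times a square modulo $\ell$. Hence $z_\ell\equiv1728\pmod\ell$, and the factor is $\big(\frac{\varphi(1728)}\ell\big)$. A prime $r$ that splits in $k$ has $\big(\frac r\ell\big)=1$, while $\big(\frac{-1}\ell\big)=-1$. So this factor is the sign of $\varphi(1728)$. ∎

### 6.2 Controlling the factor at $q$

**Lemma 7.** *There is $\alpha_1\in\Lambda$ with $q\nmid Q(\alpha_1)$ having the following property. Suppose that $\alpha\equiv\alpha_1\pmod{q\Lambda}$ and that $Q(\alpha)=\ell$ is a prime congruent to $7$ modulo $8$. Then $q$ is inert in $\mathbb Q(\sqrt{-\ell})$, and $v_q(\varphi(z_q))=1$ for at least one $D\in\{-\ell,-4\ell\}$.*

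*Proof.* Let $\mathbb W$ be the ring of Witt vectors of $\overline{\mathbb F}_q$, with Frobenius automorphism $\sigma$. Since $j_0\ne0,1728$, the family $E_t$ is the universal deformation of $E_{j_0}$. So the deformations over $\mathbb W$ correspond bijectively to the lifts $t\in\mathbb W$ of $j_0$.

Let $\alpha\in\Lambda$ with $q\nmid Q(\alpha)$. Since $R_q$ lies in a division algebra, $\mathbb Z_q[\alpha]$ is the ring of integers of the unramified quadratic extension of $\mathbb Q_q$. This proves the assertion that $q$ is inert.

We use Gross's theorem on canonical liftings [G, Propositions 2.1 and 3.3], combined with Serre–Tate theory as in [GZ, §§2–3]. It gives two facts.

* There is a unique deformation $E_{z(\alpha)}$ over $\mathbb W$ to which $\alpha$ lifts.
* Every endomorphism of $E_{z(\alpha)}\bmod q^2$ lies in $\mathbb Z_q[\alpha]+qR_q$.

The endomorphism $\alpha^\sigma=-\alpha$ lifts to $E_{\sigma z(\alpha)}$. By uniqueness $\sigma z(\alpha)=z(\alpha)$, so $z(\alpha)\in\mathbb Z_q$.

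Suppose that $z(\alpha)\equiv z(\alpha')\pmod{q^2}$. Then $\alpha'\in\mathbb Z_q[\alpha]+qR_q$. Projecting from $R_q=\mathbb Z_q[\varpi]\oplus\Lambda_q$ to $\Lambda_q$ shows that $\alpha$ and $\alpha'$ span the same line in $\Lambda/q\Lambda$.

Since $q$ is regular, $j_0$ is a simple root of $\varphi$ modulo $q$. Let $j_1\in\mathbb Z_q$ be its Hensel lift. Then
$$v_q\big(\varphi(z(\alpha))\big)=v_q\big(z(\alpha)-j_1\big)\ge1 .$$
By the previous paragraph, all $\alpha$ for which this valuation exceeds $1$ lie on a single line modulo $q$. The form $Q\bmod q$ has rank one, so it is nonzero on $q$ of the $q+1$ lines. Choose $\alpha_1$ spanning one of these other than the exceptional line.

Finally, suppose $Q(\alpha)=\ell\equiv7\pmod8$. The endomorphism ring of $E_{z(\alpha)}$ in characteristic zero is an order containing $\sqrt{-\ell}$. Its discriminant $D$ is $-\ell$ or $-4\ell$, and $z(\alpha)$ is the root $z_q$ of $H_D$. ∎

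### 6.3 A set of useful primes of positive density

By a *Chebotarev set* for a finite Galois extension $M/\mathbb Q$ we mean, up to finitely many exceptions, the set of primes whose Frobenius lies in a given nonempty union of conjugacy classes.

**Proposition 8.** *Let $Y$ exceed $q$ and all irregular primes. There is a finite Galois extension $M/\mathbb Q$, unramified at all primes greater than $Y$, and a Chebotarev set $\mathcal L$ for $M$ with the following property. Each $\ell\in\mathcal L$ lies in $\mathcal R_p$ for some $p\in\mathcal S$ with*
$$p>Y,\qquad\log p\ll\sqrt\ell(\log\ell)^2 .$$

*Proof.* Put $n_0=8\prod_{r\le Y,\,r\ne q}r$ and $n=n_0q$. All our primes will satisfy $\ell\equiv-1\pmod{n_0}$. Then every $r\le Y$ other than $q$ splits in $\mathbb Q(\sqrt{-\ell})$, so (3) applies.

It suffices to find $D\in\{-\ell,-4\ell\}$ and an inert prime $p\ne q$ with $v_p(\varphi(z_p))$ odd. Indeed, such a prime exceeds $Y$, lies in $\mathcal S$ and divides $T_D$. Lemma 1(b) then gives $\ell\in\mathcal R_p$, and (1) bounds $p$.

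As $\ell\to\infty$, the root $z_\infty$ tends to $-\infty$ for $D=-\ell$ and to $+\infty$ for $D=-4\ell$. So each of the signs $\varepsilon_{-\ell}$ and $\varepsilon_{-4\ell}$ is constant for large $\ell$.

*Case 1: one of these signs is $-1$.* Take the large primes $\ell\equiv-1\pmod n$, and let $M$ be the $n$-th cyclotomic field. Then $q$ also splits, and (3) gives the required $p$.

*Case 2: both signs are $+1$.* By Lemma 1(a) and the Chinese remainder theorem, there is $\alpha_0\in\Lambda$ with
$$Q(\alpha_0)\equiv-1\pmod{n_0},\qquad\alpha_0\equiv\alpha_1\pmod{q\Lambda}.$$
Suppose that $\ell=Q(\alpha)$ is a large prime with $\alpha\equiv\alpha_0\pmod{n\Lambda}$. By Lemma 7, for a suitable $D$ the factor at $q$ in (3) is $-1$. So the factor at some other inert prime is also $-1$, as required.

It remains to show that these primes $\ell$ contain a suitable Chebotarev set. Let $k'=\mathbb Q(\sqrt{-q})$, and let $\mathcal O\subset k'$ be the order with the same discriminant as $Q$. Identify $(\Lambda,Q)$ with an invertible ideal $\mathfrak a\subset\mathcal O$ prime to $n$, equipped with the form $\mathrm N(\gamma)/\mathrm N\mathfrak a$.

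Let $\mathfrak l$ be a degree one prime of $k'$ in the ray class of $\alpha_0\mathfrak a^{-1}\mathcal O_{k'}$ modulo $2n$. Then $\mathfrak l\mathfrak a\mathcal O_{k'}=(\xi\alpha_0)$ for some $\xi\equiv1\ (\mathrm{mod}^\times\,2n)$. Put $\alpha=\xi\alpha_0$. Since $2\mathcal O_{k'}\subset\mathcal O$, a check at each prime shows that $\alpha\in\mathfrak a$ and $\alpha\equiv\alpha_0\pmod{n\mathfrak a}$. Moreover $Q(\alpha)=\mathrm N\mathfrak l$.

The norms of such $\mathfrak l$ form a Chebotarev set for the ray class field $M$ of $k'$ modulo $2n$. This field is Galois over $\mathbb Q$ and unramified at all primes greater than $Y$. ∎

### 6.4 Counting

It suffices to prove the last assertion of Theorem B. Indeed, if $S(x)\ll x^{1/4}$ fails, the other assertions hold trivially. So assume that $S(x)\ll x^\theta$ with $\theta<1/2$.

Put $h_p=h(-4p)$. By Siegel's theorem $h_p\gg_\varepsilon p^{1/2-\varepsilon}$, so $\sum_{p\in\mathcal S}1/h_p$ converges. Fix $Y$ as in Proposition 8, so large that
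$$\sum_{p\in\mathcal S,\ p>Y}\frac{6d}{h_p}\le\frac14 .$$
Let $M$ and $\mathcal L$ be given by the proposition, and let $\rho>0$ be the density of $\mathcal L$. We bound the number of primes of $\mathcal L$ up to $X$ that lie in $\mathcal R_p$, for $p\in\mathcal S$ with $p>Y$, in three ways.

*Fixed $p$.* Let $M_p$ be the ring class field of discriminant $-4p$, which has degree $2h_p$ over $\mathbb Q$. Apart from finitely many exceptions, the primes in $\mathcal R_p$ have Frobenius in a set of at most $6d$ elements of $\operatorname{Gal}(M_p/\mathbb Q)$. Indeed, each form accounts for a class and its inverse, and $h(-4p)\le3h(-p)$ when $-p$ is a discriminant.

An inertia group at $p$ contains a reflection. The normal subgroup generated by a reflection contains $\operatorname{Cl}(-4p)^2$, and so has index at most $2$ by genus theory. Since $M$ is unramified at $p$, it follows that $[M\cap M_p:\mathbb Q]\le2$. By the Chebotarev density theorem for $MM_p$, the set $\mathcal L\cap\mathcal R_p$ has density at most
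$$2\rho\cdot\frac{6d}{2h_p}=\frac{6d\rho}{h_p}.\tag{4}$$

*The range $p\le X^{1/200}$.* Thorner and Zaman [TZ, Corollary 1.3] prove the following, with absolute implied constants. A primitive positive definite form of discriminant $-\Delta$ represents $O(\operatorname{Li}(X)/h(-\Delta))$ primes up to $X$, provided that $X\gg\Delta^{164}$. So for large $X$,
$$\#\{\ell\le X:\ell\in\mathcal R_p\}\le C\,\frac{\pi(X)}{h_p},\tag{5}$$
where $C$ depends only on $d$. Fix $Z>Y$ with $C\sum_{p\in\mathcal S,\,p>Z}1/h_p\le\rho/4$.

*The range $p>X^{1/200}$.* Lemma 2 with $m=1$ gives the bound $d(1+7X/\sqrt p)$. Our assumption on $S$ gives
$$\sum_{p\in\mathcal S,\ p>X^{1/200}}\frac X{\sqrt p}\ll X^{1-(1/2-\theta)/200}=o(\pi(X)).\tag{6}$$

Now take $X=c_2(\log x)^2/(\log_2x)^4$ with $c_2>0$ small. By Proposition 8, every $\ell\in\mathcal L$ up to $X$ lies in $\mathcal R_p$ for some $p\in\mathcal S\cap(Y,x]$. Use (4) for the finitely many $p\le Z$, use (5) for $Z<p\le X^{1/200}$, and use Lemma 2 with (6) for the rest. This gives
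$$(\rho+o(1))\,\pi(X)\le\Big(\frac\rho4+\frac\rho4+o(1)\Big)\pi(X)+d\,S(x).$$
Hence, for all large $x$,
$$S(x)\gg\pi(X)\gg\frac{(\log x)^2}{(\log_2x)^5}.\qquad∎$$
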